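\documentclass{amsart}
\usepackage{amsmath, amssymb, mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem*{conventions}{Conventions}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Fano manifolds of fixed coindex]
{Fano manifolds of fixed coindex: \\ Non-vanishing and classification in large dimension}
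\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k$, a complex Fano manifold of coindex $k$ and of sufficiently large dimension is a \emph{weighted complete intersection}. This was known for $k \le 3$ from the classifications of Kobayashi--Ochiai, Fujita and Mukai. Nothing is assumed about the fundamental linear system, and the bound on the dimension is explicit.

The main step is an \emph{effective non-vanishing theorem}: on a Fano manifold of index $r$ the fundamental divisor has at least $r - B_k$ independent sections, where $B_k$ depends only on the coindex. It is deduced from an upper bound for the number of solutions of the differential equations which sections satisfy along lines.

As an application, Fano $n$-folds of index $n-3$ form exactly thirteen deformation families when $n$ is large.
\end{abstract}

\maketitle

\tableofcontents

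\numberwithin{equation}{section}
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview}
This paper is concerned with Fano manifolds whose index is close to their dimension. Let $X$ be a Fano $n$-fold. Its \emph{index} is the largest integer $r$ such that $-K_X = rH$ for a line bundle $H$. One calls $H$ the \emph{fundamental divisor} and
$$
k := n + 1 - r
$$
the \emph{coindex}. Kobayashi and Ochiai \cite{KO} showed that $k \ge 0$, and that $X$ is a projective space for $k = 0$ and a quadric for $k = 1$. The case $k = 2$ was classified by Fujita \cite{Fu}. The case $k = 3$ was classified by Mukai \cite{Mu}, assuming that $|H|$ has a smooth member, which was later proved by Mella \cite{Me}. Every manifold of dimension $n > 10$ in these lists is a weighted complete intersection.

It is natural to ask whether, for every $k$, only weighted complete intersections survive in large dimension. This is an intrinsic version of Hartshorne's problem on complete intersections \cite{Ha}. For embedded manifolds, results of this type are known when the degree is small compared with the dimension \cite{Ha, ESS} or the equations are quadratic \cite{IR}.

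For an abstract Fano manifold the first difficulty is that $H$ is not known to have a single section. The inequality $h^0(X, H) > 0$ is a case of the effective non-vanishing conjecture of Ambro and Kawamata \cite{Am, Ka}. For $k \le 3$ it follows from Riemann--Roch. For $k = 4$, Liu \cite{Liu} proved that $h^0(X, H) \ge n - 2$, following work of Floris \cite{Flo}, and Ottem--Schreieder \cite{OS} showed that $|H|$ has a smooth member if $n \ge 5$. These results rest on an inequality for $c_2(X)$, and they do not give a classification. For larger $k$ the Riemann--Roch formula involves more and more Chern numbers of unknown sign.

We answer the question affirmatively for all $k$, and along the way we prove the non-vanishing conjecture for $H$ whenever $n$ is large compared with $k$. To our knowledge the classification statement is new for every $k \ge 4$, and the non-vanishing for every $k \ge 5$.

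\begin{conventions}
We work over $\C$ and assume $k \ge 1$. The section ring of $X$ is
$$
R = \bigoplus_{j \ge 0} R_j, \qquad R_j = H^0(X, jH).
$$
We say that $X$ is a \emph{weighted complete intersection} if $R$ is the quotient of a positively graded polynomial ring by a homogeneous regular sequence (cf.~\cite{Mo}). The degree of an equation is allowed to equal the weight of a variable.
\end{conventions}

\subsection{Outline of the contents}

\subsubsection{Differential equations along lines}
If $n > 2k$ then $X$ is covered by rational curves of $H$-degree one. A section of $jH$ restricts to a polynomial of degree at most $j$ on each of them. Hence it solves an overdetermined system of linear differential equations of order $j + 1$. In \S\ref{s:1} we pass to leading terms at a general point and obtain
$$
h^0(X, jH) \le \dim\, U(\fg)\Big/\sum_{\alpha \in \Gamma} U(\fg)\, \alpha^{j + 1}.
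$$
Here $\fg$ is a graded nilpotent Lie algebra of dimension $n$, and $\Gamma \subset \fg$ is a cone of codimension $k$ which generates $\fg$.

In \S\ref{s:2} we show that, in all but a bounded number of directions, this quotient is no larger than a space of polynomials of degree at most $j$. Put
\begin{equation} \label{const}
C_k = \big(2k(k + 1)\big)^{2k(k + 1)}, \qquad B_k = 6k^2\, 2^k\, C_k .
\end{equation}

\begin{theorem}[Uniform upper bound] \label{t:upper}
Let $X$ be a Fano $n$-fold of coindex $k$ with $n > 2k$. Then for all $j \ge 0$,
$$
h^0(X, jH) \le C_k \binom{n + j}{n}.
$$
In particular $H^n \le C_k$.
\end{theorem}

Rational curves have long been used to bound the degree of a Fano manifold; see Nadel \cite{Na}, and Hwang \cite{Hw} for the use of their tangent directions. A bound on multiplicities of divisors gives an estimate for $H^n$ which is exponential in $n$. What matters in Theorem \ref{t:upper} is that $C_k$ depends neither on $n$ nor on $j$.

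\subsubsection{From upper bounds to sections}
By Kodaira vanishing, $h^0(X, jH)$ is the product of a binomial coefficient and a polynomial in $j$ of degree $k$. Theorem \ref{t:upper} shows that this polynomial stays bounded on a range of integers whose length is proportional to $n$. So it varies slowly, and its value at $j = 1$ is close to its value at $j = 0$.

\begin{theorem}[Effective non-vanishing] \label{t:nonvan}
Let $X$ be a Fano manifold of index $r$ and coindex $k$. Then
$$
h^0(X, H) \ge r - B_k.
$$
\end{theorem}

\subsubsection{The section ring and the classification}
The two theorems bound the $\Delta$-genus of $(X, H)$, and hence the dimension of the base locus of $|H|$. From this we find a system of parameters of $R$ which consists of linear forms, apart from boundedly many elements of bounded degree. The linear forms define a flat morphism from $\Spec R$ to an affine space. For large $n$, the fiber through the vertex is isomorphic to another fiber, and that one lies in the smooth locus.

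\begin{theorem}[Classification in large dimension] \label{t:main}
For each $k$ there is an explicit integer $n_0(k)$ such that every Fano manifold of coindex $k$ and dimension $n \ge n_0(k)$ is a weighted complete intersection.
\end{theorem}

\begin{corollary} \label{c:main}
Let $X$ be a Fano manifold of coindex $k$ and dimension $n \ge n_0(k)$.
\begin{itemize}
\item[(1)] A general member of $|H|$ is smooth.
\item[(2)] The Hilbert series of $R$ is $h(t)/(1 - t)^{n + 1}$, where $h$ has degree $k$ and is a product of cyclotomic polynomials $\Phi_i$ with $i \ge 2$. In particular
$$
n + 1 - k \le h^0(X, H) \le n + 1 + k, \qquad H^n \le 2^k.
$$
\item[(3)] The deformation type of $X$ is determined by $n$ and $h(t)$.
\item[(4)] For $k = 4$ there are exactly thirteen deformation types in each dimension $n \ge n_0(4)$.
\end{itemize}
\end{corollary}

\begin{remark}
The number $n_0(k)$ is defined in (\ref{n0}). It satisfies $\log\log n_0(k) = O(k^2 \log k)$ and is presumably very far from optimal. The Grassmannian $G(2, k + 3)$ shows that one needs $n > 2k + 2$ for $k \ge 2$. We do not know whether a bound linear in $k$ suffices.
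\end{remark}

\section{Differential equations along lines} \label{s:1}

In this section Theorem \ref{t:upper} is reduced to a problem on enveloping algebras (Proposition \ref{p:symbol}). Throughout, $X$ is a Fano $n$-fold with $n > 2k$, that is, $2r > n + 2$. By a theorem of Wi\'sniewski \cite{Wi}, this inequality implies ${\rm Pic}\, X \cong \mathbb{Z}$.

\subsection{The distribution spanned by lines}
A \emph{line} is a morphism $f: \PP^1 \to X$ with $\deg f^*H = 1$. It is \emph{standard} if
\begin{equation} \label{standard}
f^*T_X \cong \OO(2) \oplus \OO(1)^{\oplus (r - 2)} \oplus \OO^{\oplus k}.
\end{equation}
A standard line is an immersion, since a nonzero map from $\OO(2)$ to the bundle (\ref{standard}) vanishes nowhere.

By Mori's theorem, every point of $X$ lies on a rational curve of anticanonical degree at most $n + 1$ \cite[V.1.6]{Ko1}. Since $n + 1 < 2r$, such a curve is a line. So there is a dominating family of lines. Its members cannot break, and therefore its general member is standard \cite[IV.2.9]{Ko1}.

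Fix a connected component $M$ of the open subscheme of ${\rm Hom}(\PP^1, X)$ formed by standard lines. It is smooth and invariant under ${\rm Aut}\, \PP^1$, and the evaluation $M \to X$, $f \mapsto f(0)$, is a smooth morphism. For $x$ in its image let $M_x$ be the fiber, and put
$$
\Gamma_x := \overline{\{ f'(0) \mid f \in M_x \}} \subset T_x X.
$$
The differential of $f \mapsto f'(0)$ on $M_x$ is the evaluation of $H^0(f^*T_X(-1))$ at $0$. By (\ref{standard}) it has constant rank $r - 1$. Hence $\Gamma_x$ is a cone of pure dimension
$$
r - 1 = n - k.
$$
It may a priori be reducible, singular, or contained in a hyperplane.

The evaluation has local sections through every point of $M$. Thus on the Zariski open set where the span of $\Gamma_x$ has maximal dimension, these spans form a subbundle $D \subset T_X$. Define
$$
D^0 = 0, \qquad D^1 = D, \qquad D^{i + 1} = D^i + [D, D^i].
$$
After shrinking the open set to a dense open set $X^\circ$, all the $D^i$ are subbundles. Every line in $M$ is tangent to $D$ at its points in $X^\circ$, because $M$ is invariant under ${\rm Aut}\, \PP^1$.

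The following fact is well known from the work of Hwang and Mok \cite{HM}.

\begin{lemma} \label{l:generate}
We have $D^i = T_{X^\circ}$ for large $i$.
\end{lemma}

\begin{proof}
The union of the $D^i$ extends to a saturated subsheaf $\mathscr{F} \subset T_X$ which is closed under the bracket. Suppose that it has corank $q \ge 1$. It is a subbundle outside a closed set of codimension at least two. A general $f \in M$ avoids this set \cite[II.3.7]{Ko1} and is tangent to $\mathscr{F}$. The Bott connection then induces a holomorphic connection on $f^*(T_X/\mathscr{F})$, so this bundle has degree zero.

Since ${\rm Pic}\, X \cong \mathbb{Z}$, the line bundle $\det (T_X/\mathscr{F})$ is trivial. Its dual is a subsheaf of $\Omega^q_X$. This contradicts $H^0(X, \Omega^q_X) = 0$.
\end{proof}

\subsection{The symbol module}
Fix $x \in X^\circ$ and write $\Gamma = \Gamma_x$. The bracket of vector fields makes
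$$
\fg = \bigoplus_{i \ge 1} \fg_i, \qquad \fg_i = D^i_x/D^{i - 1}_x,
$$
into a graded Lie algebra generated by $\fg_1$. This is Tanaka's \emph{symbol algebra} of $D$ at $x$ \cite{Ta}. It has dimension $n$ by Lemma \ref{l:generate}, and $\Gamma$ spans $\fg_1$.

\begin{definition}
For $j \ge 0$, let $I_j$ be the graded left ideal of the enveloping algebra $U(\fg)$ generated by the elements $\alpha^{j + 1}$ with $\alpha \in \Gamma$. We call $U(\fg)/I_j$ the \emph{symbol module}.
\end{definition}

The next proof uses the weighted order of a function along a distribution, as in the theory of differential equations on filtered manifolds \cite{Mor}.

\begin{proposition} \label{p:symbol}
For all $j \ge 0$, we have $h^0(X, jH) \le \dim U(\fg)/I_j$.
\end{proposition}

\begin{proof}
Let $\OO_x$ be the ring of holomorphic germs at $x$, with maximal ideal $\fm_x$. Let $F^a \subset \OO_x$ be the set of germs $\varphi$ such that
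$$
(v_1 \cdots v_i\, \varphi)(x) = 0
$$
for all $0 \le i < a$ and all germs $v_1, \ldots, v_i$ of sections of $D$. Thus $F^a = \OO_x$ for $a \le 0$ and $F^1 = \fm_x$. The Leibniz rule gives $F^a F^b \subset F^{a + b}$. A section of $D^i$ maps $F^a$ into $F^{a - i}$. By Lemma \ref{l:generate}, the ideal $\bigcap_a F^a \subset \fm_x$ is stable under all vector fields, so it is zero.

Put $A = \bigoplus_a A_a$ with $A_a = F^a/F^{a + 1}$. A section of $D^i$ whose value at $x$ lies in $D^{i - 1}_x$ belongs to $D^{i - 1} + \fm_x D^i$, so it maps $F^a$ into $F^{a - i + 1}$. Hence $\fg$ acts on $A$, and $\fg_i$ lowers the degree by $i$. We obtain pairings
$$
U(\fg)_a \times A_a \to A_0 = \C .
$$
By the definition of $F^{a + 1}$, they embed $A_a$ into the dual of $U(\fg)_a$.

Choose a local frame of $H$ at $x$ and regard $H^0(X, jH)$ as a subspace $E \subset \OO_x$. The associated graded space $\gr E \subset A$ has dimension $h^0(X, jH)$. It does not depend on the frame, since multiplication by a unit acts on $A$ as a nonzero constant. We claim that
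\begin{equation} \label{kill}
\alpha^{j + 1} \cdot \gr E = 0 \qquad \text{for all } \alpha \in \Gamma.
\end{equation}

By continuity we may take $\alpha = f'(0)$ with $f \in M_x$. As the evaluation is smooth, there is a polydisc $S \subset M$ of dimension $n - 1$, centered at $f$, which it embeds as a hypersurface transversal to $\alpha$. Then
$$
S \times \PP^1 \to X, \qquad (s, t) \mapsto f_s(t)
$$
is a local biholomorphism at $(f, 0)$. In these coordinates $v = \partial/\partial t$ is a section of $D$ with $v(x) = \alpha$. After shrinking $S$, the pullback of $H$ to $S \times \PP^1$ is isomorphic to the pullback of $\OO_{\PP^1}(1)$. In the resulting frame of $H$, every element of $E$ is a polynomial in $t$ of degree at most $j$. Thus $v^{j + 1} E = 0$, and (\ref{kill}) follows by taking leading terms.

By (\ref{kill}), $\gr E$ pairs to zero with $I_j$. So it embeds into the graded dual of $U(\fg)/I_j$.
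\end{proof}

\section{The size of the symbol module} \label{s:2}

This section is purely algebraic. We use only the following data: a graded Lie algebra $\fg = \bigoplus_{i \ge 1} \fg_i$ of dimension $n$ generated by $\fg_1$, and a closed cone $\Gamma \subset \fg_1$ of pure dimension $n - k > 0$ which spans $\fg_1$. Note that
$$
\dim\, [\fg, \fg] = n - \dim \fg_1 \le k.
$$
We separate a subalgebra of bounded dimension from the remaining commutative directions, and estimate the two contributions in turn.

\subsection{A transversal subalgebra}

\begin{lemma} \label{l:slice}
There are nonzero elements $\alpha_1, \ldots, \alpha_g \in \Gamma$ such that the subalgebra $\fh \subset \fg$ which they generate has the following properties.
\begin{itemize}
\item[(1)] $[\fg, \fg] \subset \fh$.
\item[(2)] Each $\alpha_l$ is a smooth point of an irreducible component $\Gamma'$ of $\Gamma$ with $T_{\alpha_l} \Gamma' + \fh = \fg$.
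\item[(3)] $\dim \fh \le 2k(k + 1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q = \dim\, [\fg, \fg]$, and let $\kappa = k - q$ be the codimension of $\Gamma$ in $\fg_1$. The span of one component has codimension at most $\kappa$ in $\fg_1$. So there are components $\Gamma_1, \ldots, \Gamma_e$, with $e \le \kappa + 1$, whose union $\Gamma^*$ spans $\fg_1$. We choose $2k$ nonzero smooth points on each of them. Such choices form an irreducible variety. Consider the following Zariski open conditions on it.

(i) \emph{The chosen points generate a subalgebra containing $[\fg, \fg]$.} The space $\fg_2$ has a basis of elements $[\gamma, \gamma']$ with $\gamma, \gamma' \in \Gamma^*$. For $i \ge 2$, the space $\fg_{i + 1}$ has a basis of elements $[\gamma, y]$ with $\gamma \in \Gamma^*$ and $y \in \fg_i$. At most $2q \le 2k$ elements of $\Gamma^*$ occur here, so the condition can be satisfied.

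(ii) \emph{For a given one of the chosen points, say $\alpha \in \Gamma_a$, the chosen points span $\fg_1/T_\alpha \Gamma_a$.} This quotient has dimension $\kappa$ and is spanned by $\Gamma^*$. Besides $\alpha$ we are free to choose $2k - 1 \ge \kappa$ points on each component, so this condition can be satisfied too.

A general choice satisfies (i) and all the conditions (ii). This gives (1) and (2). Finally,
$$
\dim \fh \le 2k(\kappa + 1) + q \le 2k(k + 1). \qedhere
$$
\end{proof}

\begin{notations}
Fix $\alpha_1, \ldots, \alpha_g$ and $\fh$ as in Lemma \ref{l:slice}. Put $m = \dim \fh$ and $\fa = \fg/\fh$. For $b \ge 0$ let
$$
J_b = \sum_{l = 1}^g U(\fh)\, \alpha_l^{b + 1}, \qquad e_b = \dim U(\fh)/J_b.
$$
\end{notations}

\subsection{Reduction to the subalgebra}
Each $\alpha_l$ can be moved inside $\Gamma$ in every direction of $\fa$. Differentiating the relation $\alpha^{j + 1} = 0$ in such a direction trades a factor $\alpha_l$ for a factor in $\fa$.

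\begin{proposition} \label{p:reduce}
For all $j \ge 0$,
$$
\dim U(\fg)/I_j \le \sum_{i = 0}^j e_{j - i}\, \dim \Sym^i \fa .
$$
\end{proposition}

\begin{proof}
Let $U^{(i)} \subset U(\fg)$ be the span of the products of elements of $\fg$ in which at most $i$ factors lie outside $\fh$. This is an increasing and exhaustive filtration. Since $[\fg, \fg] \subset \fh$, the Poincar\'e--Birkhoff--Witt theorem gives an isomorphism of algebras
$$
\gr U(\fg) \cong \Sym \fa \otimes U(\fh),
$$
whose $i$-th piece is $\Sym^i \fa \otimes U(\fh)$. The space $\gr I_j$ is a left ideal in this algebra, and it has the same codimension as $I_j$.

Fix $l$ and $y \in \fa$. By Lemma \ref{l:slice} (2) there is a holomorphic arc
$$
\alpha(\epsilon) = \alpha_l + \epsilon y_1 + \epsilon^2 y_2 + \cdots \in \Gamma
$$
such that $y_1$ maps to $y$. The elements $\alpha(\epsilon)^{j + 1}$ lie in a finite dimensional subspace of $I_j$, so their Taylor coefficients lie in $I_j$.

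For $0 \le i \le j + 1$, the coefficient of $\epsilon^i$ belongs to $U^{(i)}$, because $\alpha_l \in \fh$. Those of its terms which involve some $y_a$ with $a \ge 2$ belong to $U^{(i - 1)}$. Hence its class in $U^{(i)}/U^{(i - 1)}$ is
$$
\binom{j + 1}{i}\, y^i \otimes \alpha_l^{j + 1 - i}.
$$
The powers $y^i$ span $\Sym^i \fa$. Therefore $\gr I_j$ contains $\Sym^i \fa \otimes J_{j - i}$ for $i \le j$, and all of $\Sym^i \fa \otimes U(\fh)$ for $i > j$.
\end{proof}

\subsection{The estimate on the subalgebra}
On $\fh$ a rough count is enough. We differentiate and propagate multiplicities along chains of curves, a method familiar from \cite{Na, ELK}.

\begin{lemma} \label{l:chain}
For all $b \ge 0$,
$$
e_b \le \binom{mb + m}{m} \le m^m \binom{b + m}{m}.
$$
\end{lemma}

\begin{proof}
Let $G$ be the unipotent group with Lie algebra $\fh$. Let $U(\fh)$ act on $\C[G]$ by left invariant differential operators. Both spaces are graded, and the pairing $(u, \varphi) \mapsto (u\varphi)(1)$ is perfect in each degree. So $e_b$ is the dimension of the annihilator of $J_b$, which is
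$$
E_b = \{ \varphi \in \C[G] \mid \alpha_l^{b + 1} \varphi = 0 \text{ for all } l \}.
$$
An element of $E_b$ has degree at most $b$ on every curve $t \mapsto z \exp(t\alpha_l)$, $z \in G$. The space $E_b$ is stable under right invariant vector fields, since they commute with the left invariant ones.

Suppose that $\varphi \in E_b$ has multiplicity at least $\mu > b$ at $z$. Its right invariant derivatives of order less than $\mu - b$ lie in $E_b$ and have multiplicity at least $b + 1$ at $z$. So they vanish on the curves $z \exp(\C \alpha_l)$. Thus $\varphi$ has multiplicity at least $\mu - b$ at every point of these curves.

The closure of a product $\exp(\C\alpha_{l_1}) \cdots \exp(\C\alpha_{l_i})$ is irreducible. If no further factor increases its dimension, then it is stable under right multiplication by all the groups $\exp(\C\alpha_l)$, and so it equals $G$. Hence some product with at most $m$ factors is dense in $G$.

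It follows that an element of $E_b$ with multiplicity greater than $mb$ at $1$ vanishes identically. So $E_b$ embeds into the space of $mb$-jets at $1$, which gives the first inequality. The second follows from $mb + i \le m(b + i)$ for $1 \le i \le m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
By Propositions \ref{p:symbol} and \ref{p:reduce} and Lemma \ref{l:chain}, the number $h^0(X, jH)$ is at most the coefficient of $t^j$ in
$$
\frac{1}{(1 - t)^{n - m}} \cdot \frac{m^m}{(1 - t)^{m + 1}} = \frac{m^m}{(1 - t)^{n + 1}}.
$$
We have $m^m \le C_k$ by Lemma \ref{l:slice} (3). Letting $j \to \infty$ gives $H^n \le C_k$.
\end{proof}

\section{Structure of the section ring via non-vanishing} \label{s:3}

In this section we prove Theorems \ref{t:nonvan} and \ref{t:main}. We first record the consequences of Kodaira vanishing which will be used.

Let $P(j) = \chi(X, jH)$. Then $P(j) = h^0(X, jH)$ for $j > -r$. In particular
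$$
P(0) = 1, \qquad P(-1) = \cdots = P(1 - r) = 0,
$$
while $P(-r) = (-1)^n$ by Serre duality. Hence
\begin{equation} \label{hilb}
\sum_{j \ge 0} P(j)\, t^j = \frac{h(t)}{(1 - t)^{n + 1}}, \qquad \deg h = k, \quad h(0) = 1, \quad h(1) = H^n.
\end{equation}
Moreover $H^i(X, jH) = 0$ for $0 < i < n$ and all $j \in \mathbb{Z}$. So $R$ is a Cohen--Macaulay ring of dimension $n + 1$. The complement of the vertex in $\Spec R$ is a principal $\C^\times$-bundle over $X$, and is therefore smooth.

\subsection{Existence of fundamental sections}

\begin{proof}[Proof of Theorem \ref{t:nonvan}]
We may assume $r > B_k$. Then $r \ge k^2$ and $n > 2k$. Write
$$
P(j) = \binom{r - 1 + j}{r - 1}\, Q(j),
$$
where $Q$ is a polynomial of degree $k$. Thus $Q(0) = 1$ and $h^0(X, H) = r\, Q(1)$. For integers $0 \le j \le r/k$, Theorem \ref{t:upper} gives
\begin{equation} \label{Qbound}
0 \le Q(j) \le C_k \prod_{l = r}^{n} \frac{l + j}{l} \le C_k \Big(1 + \frac{1}{k}\Big)^k < 3C_k .
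\end{equation}

Let $s = \lfloor r/k^2 \rfloor$, so that $s \ge 1$ and $s \ge r/(2k^2)$. We interpolate $Q$ at the nodes $0, s, \ldots, ks$, where (\ref{Qbound}) applies. Newton's formula reads
$$
Q(su) = 1 + \sum_{i = 1}^k \delta_i \binom{u}{i}, \qquad \delta_i = \sum_{l = 0}^i (-1)^{i - l} \binom{i}{l} Q(ls).
$$
By (\ref{Qbound}), $|\delta_i| \le 2^{i - 1} \cdot 3C_k$. For $0 \le u \le 1$ and $i \ge 1$ we have $|\binom{u}{i}| \le u$. Taking $u = 1/s$, we get
$$
|h^0(X, H) - r| = r\, |Q(1) - 1| \le \frac{r}{s} \cdot 3 \cdot 2^k C_k \le B_k . \qedhere
$$
\end{proof}

\subsection{A system of parameters}

\begin{notations}
The following integers depend only on $k$:
\begin{equation} \label{n0}
\begin{split}
\beta &= B_k + C_k + k, \qquad j_0 = k + \beta^2, \qquad \ell = C_k\, j_0^{\beta}, \\
N &= 2^{3\beta + 2} \ell^3, \qquad n_0(k) = \beta + N.
\end{split}
\end{equation}
From now on we assume $n \ge n_0(k)$. In particular $n > 2k$ and $r > B_k$, so $|H|$ is not empty.
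\end{notations}

Fujita's inequality \cite[Theorem 4.2]{Fu} states that for an ample line bundle $H$ on a projective variety $X$ of dimension $n$,
$$
\dim \Bs |H| < n + H^n - h^0(X, H),
$$
where $\dim \emptyset = -1$. By Theorems \ref{t:upper} and \ref{t:nonvan}, the right-hand side is at most $\beta$. Hence
\begin{equation} \label{base}
\dim \Bs |H| \le \beta - 1.
\end{equation}

We need a free multiple of $H$ which is bounded independently of $n$. The theorem of Angehrn and Siu \cite{AS} gives a multiple which is quadratic in $n$. However, (\ref{base}) allows us to start their induction in dimension $\beta - 1$. We quote that induction in the following form.

\begin{lemma}[Angehrn--Siu] \label{l:AS}
Let $H$ be an ample line bundle on a projective manifold $X$, and let $\Delta \equiv \lambda H$ be an effective $\mathbb{Q}$-divisor. Suppose that the non-klt locus of $(X, \Delta)$ contains a point $x$ and has dimension at most $w$. Then for every $\epsilon > 0$ there is an effective $\mathbb{Q}$-divisor $\Delta' \equiv \lambda' H$, with
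$$
\lambda' < \lambda + \tfrac{1}{2} w(w + 1) + \epsilon,
$$
such that $x$ is an isolated point of the non-klt locus of $(X, \Delta')$.
\end{lemma}

See \cite[\S 6]{Ko2} or \cite[\S 10.4]{La}. In each step one scales the divisor to the log canonical threshold at $x$, and perturbs it slightly so that the non-klt locus has a single component $Z$ through $x$. Since $H^{\dim Z} \cdot Z \ge 1$, the dimension of this component can then be lowered by adding any multiple of $H$ greater than $\dim Z$.

\begin{proposition} \label{p:free}
The linear system $|j_0 H|$ is base point free.
\end{proposition}

\begin{proof}
It is enough to treat a point $x \in \Bs |H|$. Let $H_0, \ldots, H_n$ be general members of $|H|$, and put
$$
\Delta = \frac{n}{n + 1} (H_0 + \cdots + H_n) \equiv nH.
$$
By Bertini's theorem $(X, \Delta)$ is klt outside $\Bs |H|$. It is not klt at $x$, since ${\rm mult}_x \Delta \ge n$. By (\ref{base}), Lemma \ref{l:AS} applies with $w = \beta - 1$. It gives $\Delta' \equiv \lambda' H$ with
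$$
\lambda' < n + 1 + \beta^2 = j_0 + r,
$$
such that $x$ is an isolated zero of the multiplier ideal $\mathscr{J}(\Delta')$.

As $j_0 H = K_X + (j_0 + r)H$, Nadel vanishing gives $H^1(X, \mathscr{J}(\Delta') \otimes j_0 H) = 0$. So all sections of $j_0 H$ on the zero scheme of $\mathscr{J}(\Delta')$ extend to $X$. One of them is nonzero at $x$.
\end{proof}

\begin{proposition} \label{p:hsop}
Let $p = n + 1 - \beta$. There are algebraically independent elements
$$
x_1, \ldots, x_p \in R_1, \qquad u_1, \ldots, u_\beta \in R_{j_0},
$$
such that $R$ is a free module over $\C[x, u]$. It has a homogeneous basis with at most $\ell$ elements, all of degree at most $(\beta + 1) j_0$.
\end{proposition}

\begin{proof}
Take $x_1, \ldots, x_p$ general. Outside $\Bs |H|$, their common zero set has dimension at most $n - p = \beta - 1$. By (\ref{base}) the whole zero set has dimension at most $\beta - 1$. By Proposition \ref{p:free}, general $u_1, \ldots, u_\beta$ have no common zero on it.

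These $n + 1$ elements therefore form a homogeneous system of parameters. Since $R$ is Cohen--Macaulay, it is free over $\C[x, u]$. By (\ref{hilb}), the degrees of a homogeneous basis have the generating polynomial
$$
h(t)\, (1 + t + \cdots + t^{j_0 - 1})^\beta .
$$
Its value at $t = 1$ is $H^n j_0^\beta \le \ell$, and its degree is $k + \beta(j_0 - 1) \le (\beta + 1) j_0$.
\end{proof}

\subsection{Moving the vertex into the smooth locus: The end of the proof}
The last step uses the fact that fewer than $p$ forms of positive degree in $p$ variables have a nontrivial common zero. Arguments of this kind are familiar from Babylonian tower theorems; see \cite{BV, Fle}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\{b_i\}$ be the basis in Proposition \ref{p:hsop}. Write the multiplication table of $R$ as
\begin{equation} \label{table}
b_i b_{i'} = \sum_{i''} \sum_{\nu \in \mathbb{Z}_{\ge 0}^\beta} c^{i''}_{i i' \nu}(x)\, u^\nu\, b_{i''},
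\end{equation}
where the $c^{i''}_{i i' \nu}$ are homogeneous polynomials in $x_1, \ldots, x_p$. For degree reasons only monomials $u^\nu$ with $|\nu| \le 2\beta + 2$ occur. There are $\binom{3\beta + 2}{\beta} \le 2^{3\beta + 2}$ of these. So at most $N$ of the polynomials $c^{i''}_{i i' \nu}$ are nonzero.

Since $p > N$, those of positive degree have a common zero $a \in \C^p \setminus \{0\}$. Then every $c^{i''}_{i i' \nu}$ takes the same value at $a$ and at $0$. By (\ref{table}) there is an isomorphism of $\C[u]$-algebras
\begin{equation} \label{iso}
R/(x_1 - a_1, \ldots, x_p - a_p) \cong R/(x_1, \ldots, x_p).
\end{equation}

The left-hand side is the ring of the fiber over $a$ of the flat morphism $\Spec R \to \C^p$. This fiber misses the vertex, so it is cut out by a regular sequence in a smooth variety. Hence all of its local rings are complete intersections.

By (\ref{iso}), the same holds for the local ring $R_\fm/(x_1, \ldots, x_p)$, where $\fm$ is the irrelevant ideal of $R$. Since $x_1, \ldots, x_p$ is a regular sequence, $R_\fm$ is a complete intersection \cite[Theorem 2.3.4]{BH}.

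Now write $R = S/I$ with $S$ a positively graded polynomial ring. The localization of $I$ at the irrelevant ideal is generated by a regular sequence \cite[Theorem 2.3.3]{BH}. So the number of minimal homogeneous generators of $I$ equals its height, and they form a regular sequence.
\end{proof}

\section{Consequences and examples} \label{s:4}

We keep the assumption $n \ge n_0(k)$ and prove Corollary \ref{c:main}.

\subsection{Smooth divisors and deformation types}

\begin{proof}[Proof of Corollary \ref{c:main} (1)]
By Proposition \ref{p:hsop}, the algebra $R$ is generated by $R_1$ and at most $\beta + \ell$ further elements. So at each point of the punctured cone, the differentials of the elements of $R_1$ span a space of dimension at least $n + 1 - \beta - \ell$.

Thus the members of $|H|$ which are singular at a given base point form a linear subspace of codimension at least $n + 1 - \beta - \ell$. This number exceeds $\beta - 1$. By (\ref{base}), a general member is smooth along $\Bs |H|$. It is smooth elsewhere by Bertini's theorem.
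\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main} (2)]
Let $\mathbf{a}$ be the multiset of weights and $\mathbf{d}$ the multiset of degrees in a presentation of $R$ as a complete intersection. Then
\begin{equation} \label{wci}
\frac{h(t)}{(1 - t)^{n + 1}} = \frac{\prod_{d \in \mathbf{d}} (1 - t^d)}{\prod_{a \in \mathbf{a}} (1 - t^a)}.
\end{equation}
Together with (\ref{hilb}), this shows that $h(t) = \prod_{i = 1}^k (1 - \zeta_i t)$ for roots of unity $\zeta_i \ne 1$. As $h$ has integer coefficients, it is a product of cyclotomic polynomials. The inequalities follow from $h^0(X, H) = n + 1 - \sum \zeta_i$ and $H^n = \prod (1 - \zeta_i)$.
\end{proof}

Both upper bounds in (2) are attained by intersections of $k$ quadrics.

For given $(\mathbf{a}, \mathbf{d})$, call a system of equations of degrees $\mathbf{d}$ in variables of weights $\mathbf{a}$ \emph{admissible} if, at each nonzero solution, the Jacobian matrix has rank equal to the number of equations and the stabilizer in $\C^\times$ is trivial. Weighted projective space is proper, so the admissible systems form a Zariski open subset of a vector space. They parametrize a smooth projective family over a connected base.

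\begin{proof}[Proof of Corollary \ref{c:main} (3)]
Let $X$ and $X'$ have the same $n$ and $h(t)$, and be given by admissible systems of types $(\mathbf{a}, \mathbf{d})$ and $(\mathbf{a}', \mathbf{d}')$. The polynomials $1 - t^i$ are multiplicatively independent, so (\ref{wci}) gives an equality of multisets
$$
\mathbf{a} \sqcup \mathbf{d}' = \mathbf{a}' \sqcup \mathbf{d}.
$$
Add to the presentation of $X$ new variables of weights $\mathbf{d}'$, together with the equations setting them equal to zero. Do the same for $X'$ with $\mathbf{d}$. Both manifolds are now given by admissible systems of the type $(\mathbf{a} \sqcup \mathbf{d}', \mathbf{d} \sqcup \mathbf{d}')$, so they lie in one family.
\end{proof}

\subsection{The case of coindex four}
There are fourteen products of degree four of the polynomials $\Phi_i$, $i \ge 2$. They are $\Phi_5$, $\Phi_8$, $\Phi_{10}$, $\Phi_{12}$, and the ten products of two factors taken from $\Phi_2^2, \Phi_3, \Phi_4, \Phi_6$. Thirteen of them are realized as follows. The middle column lists the weights greater than one, and the number of variables of weight one is determined by $n$.
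$$
\begin{array}{l|l|l}
\text{degrees} & \text{weights} & h(t) \\ \hline
5 & & \Phi_5 \\
2, 4 & & \Phi_2^2 \Phi_4 \\
3, 3 & & \Phi_3^2 \\
2, 2, 3 & & \Phi_2^2 \Phi_3 \\
2, 2, 2, 2 & & \Phi_2^4 \\
6 & 2 & \Phi_3 \Phi_6 \\
8 & 4 & \Phi_8 \\
2, 6 & 3 & \Phi_2^2 \Phi_6 \\
3, 4 & 2 & \Phi_3 \Phi_4 \\
4, 4 & 2, 2 & \Phi_4^2 \\
10 & 2, 5 & \Phi_{10} \\
4, 6 & 2, 2, 3 & \Phi_4 \Phi_6 \\
6, 6 & 2, 2, 3, 3 & \Phi_6^2
\end{array}
$$
These families are well known; see \cite{PS} for their members of dimensions four and five.

\begin{proof}[Proof of Corollary \ref{c:main} (4)]
We first check that a general system of each type in the table is admissible. Where some variable of weight one is nonzero, this follows from Bertini's theorem. So set these variables equal to zero. In the first ten rows there is then no nonzero solution. In the last three rows, at each nonzero solution some variable of weight two and some variable of odd weight are both nonzero. So the stabilizer is trivial. Moreover the degrees in these rows are even, so such a point is not a base point of the linear systems involved, and Bertini's theorem applies again. By adjunction the resulting manifolds are Fano of coindex four. Their Hilbert series differ, so they give thirteen deformation types.

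By (2) and (3), it remains to exclude $h = \Phi_{12}$. In that case the Hilbert series would be
$$
\frac{(1 - t^2)(1 - t^{12})}{(1 - t)^{n + 1}(1 - t^4)(1 - t^6)}.
$$
Admissibility is an open condition, so we may take the equations to be general. Whenever a degree equals a weight, we can then eliminate one variable and one equation. We arrive at an admissible system of degrees $(2, 12)$ in variables of weights $(1^{n + 1}, 4, 6)$.

The quadric involves only the variables of weight one. Hence there is a nonzero solution at which all of these vanish. It is fixed by $-1 \in \C^\times$, a contradiction.
\end{proof}

\end{document}
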